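\documentclass[10pt,a4paper]{amsart}
\usepackage{amssymb,mathtools}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\D}{\mathbf{D}}
\newcommand{\kk}{\mathbf{k}}
\newcommand{\ee}{\mathbf{e}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\WW}{\mathbf{W}}
\newcommand{\sB}{\mathsf{B}}
\newcommand{\sS}{\mathsf{S}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\jp}[1]{\langle #1\rangle}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title[Generic scattering for CSS]{Generic global existence and scattering for the self-dual Chern--Simons--Schr\"odinger equation}
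\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the self-dual Chern--Simons--Schr\"odinger equation (CSS) on $\R^2$ without symmetry. It is $L^2$-critical, and it has static solitons of every charge $8\pi N$ as well as finite-time blow-up solutions. We prove that an open and dense set of data in $L^2(\R^2)$, with no bound on the charge, gives global solutions which scatter to linear waves in both time directions. In particular, blow-up data are nowhere dense in $L^2$. More precisely, any Schwartz datum can be made to scatter by adding an arbitrarily small charge arbitrarily far away.

The proof uses no description of the singularities. A fast wave packet leaves an Aharonov--Bohm phase on the solution that it crosses, and the size of this phase is proportional to its charge. We use such phases to imitate a logarithmic barrier against concentration. By self-duality, a barrier of any positive strength prevents blow-up, while the charge needed to imitate it tends to zero with its strength.
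\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

In this paper, we show that singularities and solitons are exceptional for the self-dual Chern--Simons--Schr\"odinger equation. In the topology of the critical space, generic solutions are global and scatter, whatever their charge.

\subsection{Self-dual Chern--Simons--Schr\"odinger equation}

The model of Jackiw and Pi \cite{JP} couples a field $\phi:\R^{1+2}\to\mathbb C$ to a real connection through
\[
\D_t\phi=i(\D_1^2+\D_2^2)\phi+i|\phi|^2\phi,\qquad F_{01}=-J_2,\quad F_{02}=J_1,\quad F_{12}=-\tfrac12|\phi|^2 .
\]
Here $\D_\mu=\partial_\mu+iA_\mu$, $F_{\mu\nu}=\partial_\mu A_\nu-\partial_\nu A_\mu$, and $J=\Im(\overline\phi\,\D\phi)$ with $\D=(\D_1,\D_2)$. The system is invariant under $(\phi,A_\mu)\mapsto(e^{i\chi}\phi,A_\mu-\partial_\mu\chi)$.

\subsubsection*{Coulomb gauge}
Let $\kk(x)=\frac{(x_2,-x_1)}{4\pi|x|^2}$. In the Coulomb gauge the system becomes
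\begin{equation}\tag{CSS}\label{CSS}
i\partial_t\phi+(\nabla+iA)^2\phi-A_0\phi+|\phi|^2\phi=0,\qquad A=\kk*|\phi|^2,\quad A_0=-2\kk*J,
\end{equation}
where the convolution of two vector fields is taken with the dot product.

\subsubsection*{Symmetries and conservation laws}
The charge and the energy
\[
M[\phi]=\int|\phi|^2,\qquad E[\phi]=\frac12\int|\D\phi|^2-\frac14\int|\phi|^4
\]
are conserved, and $\partial_t|\phi|^2=-2\operatorname{div}J$. The equation is invariant under phase rotations, Euclidean motions, Galilean boosts, the $L^2$-scaling, and the time reversal $\phi\mapsto\overline\phi(-t,x_1,-x_2)$. It is also invariant under the pseudoconformal transform, which we write as
\begin{equation}\label{pc}
[\mathcal Cv](t,x)=\frac1{1+t}\,e^{\frac{i|x|^2}{4(1+t)}}\,v\Big(\frac t{1+t},\frac x{1+t}\Big).
\end{equation}

\subsubsection*{Self-duality and solitons}
Completing the square gives
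\begin{equation}\label{sd}
E[\phi]=\frac12\int|(\D_1+i\D_2)\phi|^2\geq0 .
\end{equation}
The nonzero zero-energy states are the static solitons $\sqrt8\,\frac{p_1p_2'-p_1'p_2}{|p_1|^2+|p_2|^2}$, where $p_1,p_2$ are coprime polynomials in $x_1+ix_2$ of maximal degree $N\geq1$. Their charge is $8\pi N$; see \cite{JP,ALN}. Pseudoconformal transforms of solitons blow up in finite time.

\subsection{Known results}

Without symmetry, the Cauchy problem was studied in \cite{BBS,Huh,LST,Lim}. It is locally well-posed in $H^1$ by Lim \cite{Lim}. Solutions of charge below $8\pi$ are global \cite{At}, and small localized solutions scatter by Oh--Pusateri \cite{OP}.

Much more is known for equivariant solutions $\phi=u(t,r)e^{im\theta}$. Liu--Smith \cite{LS} proved well-posedness in $L^2$, and scattering below the soliton charge. For $m\geq1$, Kim and Kwon constructed pseudoconformal blow-up solutions with prescribed small asymptotic profiles, and approximated them by global scattering solutions \cite{KK1}. In \cite{KK2} they constructed a codimension one set of blow-up data near the soliton, which is a Lipschitz manifold if $m\geq3$. Kim, Kwon, and Oh constructed finite energy blow-up for $m=0$ \cite{KKO1,KKO3}, and proved soliton resolution for equivariant $H^{1,1}$ data \cite{KKO2}. Kim \cite{Kim} showed that every $H^3$ blow-up with $m\geq1$ is pseudoconformal.

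These works lead to the expectation that blow-up is non-generic and that scattering is the only stable regime; see \cite[Section 1.3]{KK2} and the introduction of \cite{Kim}. The evidence in them concerns particular equivariant blow-up solutions. The same is true of the instability results for Schr\"odinger maps \cite{MRR} and for the Bourgain--Wang solutions of NLS \cite{MRS}.

\subsection{Main results}

We confirm this expectation in the critical topology, for arbitrary charge and without symmetry. Let $\cS$ be the Schwartz class on $\R^2$.

\begin{thm}[Generic global existence and scattering]\label{main}
There is an open and dense set $\cG\subset L^2(\R^2)$ with the following properties.
\begin{itemize}
\item (Global flow) Every $\phi_0\in\cG\cap\cS$ gives a global solution $\phi$ to \eqref{CSS}. The map $\phi_0\mapsto\phi$ extends uniquely to a locally Lipschitz map from $\cG$ to $C_b(\R;L^2)\cap L^4(\R^{1+2})$.
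\item (Scattering) For every $\phi_0\in\cG$ there are $\phi_\pm\in L^2$ such that
\[
\|\phi(t)-e^{it\Delta}\phi_\pm\|_{L^2}\to0\quad\text{as }t\to\pm\infty .
\]
\item (Regularity) If $\phi_0\in\cG\cap H^1$, then $\phi$ is the $H^1$-solution with this datum, and $\sup_{t\in\R}\|\phi(t)\|_{H^1}<\infty$.
\end{itemize}
In particular, the $H^1$ data whose solutions blow up in finite or infinite time, or fail to scatter, form a nowhere dense subset of $L^2$.
\end{thm}

Density holds in a stronger form, in which the datum is not changed on a prescribed ball.

\begin{thm}[Removal of singularities from far away]\label{far}
Let $\phi_0\in\cS$ and $\epsilon,R>0$. There is $g\in C_c^\infty(\{|x|>R\})$ such that $\|g\|_{L^2}<\epsilon$ and $\phi_0+g\in\cG$.
\end{thm}

\emph{Comments on Theorems \ref{main} and \ref{far}.}

1. \emph{Generality.} Nothing is assumed on the solution with datum $\phi_0$. It may blow up at several points, with any number of bubbles and at any rate. We are not aware of an earlier result on generic scattering, at arbitrary charge, for a non-integrable $L^2$-critical equation with solitons and blow-up.

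2. \emph{The topology.} The function $g$ is small in $L^2$ but large in $H^1$, and it is not equivariant. We do not prove density in $H^1$ or in smoother spaces. Thus the conjecture of \cite{KK2,Kim} on rotational instability under small smooth perturbations is not addressed here. For comparison, the log-log blow-up of the $L^2$-critical NLS is stable in $H^s$ for every $s>0$ \cite{CR}.

3. \emph{Solutions in $L^2$.} The published Cauchy theory without symmetry stops short of $L^2$. We therefore prove the perturbation theory that we need, namely $L^2$-stability of smooth approximate solutions. For rough data in $\cG$, the solution is the limit of smooth solutions.

4. \emph{Role of self-duality.} It enters only through the inequality $E\geq0$.

5. \emph{Related ideas.} In linear magnetic scattering, it is classical that the high velocity limit is multiplication by a phase; see for instance Weder \cite{We}. Here the fast wave is the source of the field, and we use its action on the slow wave. Hamiltonian regularizations of blow-up were studied by Merle \cite{Me} for NLS. In our argument the regularized dynamics is realized by exact solutions of the original equation. Our linear estimates are in the spirit of Kato smoothing \cite{Ka}, its many-body version by Iorio--O'Carroll \cite{IO}, and local smoothing \cite{KPV,Doi}.

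\subsection{Strategy of the proof}

By \eqref{pc}, forward scattering follows from existence on the time interval $[0,1]$. We work on this interval.

1. \emph{Fast packets act as kicks.} Let a wave packet $f$ cross the solution at time $t_1$, moving along the $x_1$-axis at speed $2K$. The crossing takes time $O(K^{-1})$, but the electric field of the packet has size $K$. As $K\to\infty$, the net effect is the \emph{kick}
\[
\phi(t_1)\mapsto e^{i\vartheta(x_2)}\phi(t_1),\qquad\vartheta'(x_2)=\frac12\int|f|^2dx_1 .
\]
The charge of the packet is twice the total variation of $\vartheta$. The limit $K\to\infty$ is taken last, so we need no estimate that is uniform up to a blow-up time.

2. \emph{A logarithmic barrier.} Let $\varrho=\int|\phi|^2dx_1$ and $\cV=1+\int\varrho^2dx_2$. Consider formally the flow of the Hamiltonian $E+\kappa\log\cV$. Since $E\geq0$, the quantity $\cV$ stays bounded, and this prevents blow-up. The new term in the equation is the potential $U=4\kappa\varrho/\cV$. If $\phi$ concentrates at scale $\lambda$, both $\cV$ and the total variation of $\varrho$ are of order $\lambda^{-1}$. So the total variation of $U$ is $O(\kappa)$ at every scale. We replace $U$ by finitely many kicks, whose total charge is $O(\kappa)$.

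3. \emph{Stability in $L^2$.} The derivative nonlinearity is a two-body operator. We factorize it through difference quotients across hyperplanes, which obey smoothing estimates. The magnetic potential of the background is not perturbative. We put it in the axial gauge, where it can be kept in the linear operator and its bounds do not depend on $K$. The resulting theory gives both the openness of $\cG$ and the limit in the first step.

\subsection*{Notation}
We write $\jp x=(1+|x|^2)^{1/2}$, $\|\cdot\|_p$ for spatial $L^p$-norms, and $\jp{\cdot,\cdot}$ for the $L^2$ inner product. The unit coordinate vectors are $\ee_1,\ee_2$. Time intervals $I=[t_0,t_0']$ have length at most $1$, and $L^pL^q=L^p(I;L^q)$. The Duhamel operator is $\cD G(t)=-i\int_{t_0}^te^{i(t-s)\Delta}G(s)ds$. We often use the Hardy--Littlewood--Sobolev inequality
\begin{equation}\label{HLS}
\||x|^{-1}*F\|_4\lesssim\|F\|_{4/3}.
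\end{equation}

\subsection*{Organization of the paper}
Section \ref{s2} introduces the axial gauge and the function spaces. Section \ref{s3} reduces the theorems to three propositions, which are proved in Sections \ref{s4}, \ref{s5}, and \ref{s6}. Appendix \ref{sA} contains the proofs of the smoothing estimates.

\section{Axial gauge and adapted function spaces}\label{s2}

\subsection{Cauchy theory}

We use the following result of Lim \cite{Lim}; for uniqueness see also Huh \cite{Huh}.

\begin{prop}\label{lwp}
For each $R>0$ there are $h_0,R'>0$ such that every datum with $\|\phi_0\|_{H^1}\leq R$ gives a unique solution $\phi\in C([-h_0,h_0];H^1)$, and $\|\phi\|_{L^\infty H^1}\leq R'$. The solution conserves $M$ and $E$ and depends continuously on $\phi_0\in H^1$. If $\phi_0\in H^s$, $s\geq1$, it stays in $H^s$ throughout its $H^1$-lifespan.
\end{prop}

The continuity equation gives $|\partial_t\|\jp x^k\phi\|_2|\lesssim_k\|\jp x^{k-1}\D\phi\|_2$. By interpolation, weights propagate as well. So Schwartz data give solutions in $C^1_t\cS$ on their lifespan.

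\begin{lem}\label{energy}
For $\phi\in H^1$ of charge $M$, we have $\|\nabla\phi\|_2\sim_M\|\D\phi\|_2$. There is $\delta_0>0$ such that, if $\|(|\phi|-\lambda)_+\|_2^2\leq\delta_0$ for some $\lambda\geq0$, then $\|\D\phi\|_2^2\lesssim E[\phi]+\lambda^2M$. In particular, solutions of charge at most $\delta_0$ are global.
\end{lem}

\begin{proof}
By \eqref{HLS} and the Gagliardo--Nirenberg inequality,
\[
\|A\phi\|_2\lesssim\|\phi\|_2\|\phi\|_4^2\lesssim M\|\nabla|\phi|\|_2 .
\]
Since $|\nabla|\phi||\leq\min(|\nabla\phi|,|\D\phi|)$, the first claim follows. Next,
\[
\|\phi\|_4^4\leq16\|(|\phi|-\lambda)_+\|_4^4+4\lambda^2M\leq C\delta_0\|\D\phi\|_2^2+4\lambda^2M .
\]
We insert this into $\|\D\phi\|_2^2=2E+\frac12\|\phi\|_4^4$.
\end{proof}

\subsection{Axial gauge}

Let $\gamma=-\frac1{4\pi}\arg$, with $\arg\in[0,2\pi)$. Then $|\gamma|\leq\frac12$ and
\[
\nabla\gamma=\kk+\tfrac12\ee_2\mathbf 1_{x_1>0}\,\delta(x_2).
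\]
Set $\chi[\phi]=\gamma*|\phi|^2$ and $\Gamma\phi=e^{i\chi[\phi]}\phi$. The map $\Gamma$ is a bijection of $\cS$, with $\Gamma^{-1}\psi=e^{-i\chi[\psi]}\psi$. It commutes with multiplication by unimodular functions.

For $\psi\in C^1(I;\cS)$, define
\begin{gather*}
a=a[\psi]=-\frac12\int_{-\infty}^{x_1}|\psi|^2dy_1,\qquad J^\psi=\Im(\overline\psi\nabla\psi)+a|\psi|^2\ee_2,\\
a_0=a_0[\psi]=\int_{-\infty}^{x_1}J_2^\psi\,dy_1,\qquad\PP=-2ia\partial_2-i(\partial_2a),
\end{gather*}
and the error
\begin{equation}\label{err}
\cE=\cE[\psi]=(i\partial_t+\Delta)\psi-\PP\psi-(a^2+a_0-|\psi|^2)\psi .
\end{equation}
Then $\partial_t|\psi|^2=-2\operatorname{div}J^\psi+2\Im(\overline\psi\cE)$. Hence $\chi=\chi[\psi]$ satisfies
\begin{equation}\label{dchi}
\nabla\chi=\kk*|\psi|^2-a\ee_2,\qquad\partial_t\chi=-2\kk*J^\psi-a_0+2\gamma*\Im(\overline\psi\cE).
\end{equation}
If $\phi$ solves \eqref{CSS}, the same computation shows that the gauge transformation by $\chi[\phi]$ turns $(A_0,A)$ into $(a_0,a\ee_2)$. Therefore $\phi$ solves \eqref{CSS} if and only if $\cE[\Gamma\phi]=0$. Note that the nonlinear terms of \eqref{err} contain no $x_1$-derivative.

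\subsection{Pair interaction}

For functions of $(x,y)\in\R^2\times\R^2$, let
\begin{gather*}
\WW=-2i\kk(x-y)\cdot(\nabla_x-\nabla_y),\qquad[\Psi\,|\,v](x)=\int\Psi(x,y)\overline{v(y)}\,dy,\\
\cT(u_1,u_2,u_3)=[\WW(u_1\otimes u_2)\,|\,u_3].
\end{gather*}
Since $\operatorname{div}\kk=0$,
\begin{equation}\label{Tuvv}
\cT(u,v,v)=-2i(\kk*|v|^2)\cdot\nabla u-2\big(\kk*\Im(\overline v\nabla v)\big)u .
\end{equation}
Thus $\cT(\phi,\phi,\phi)$ collects the terms of \eqref{CSS} that are nonlinear and contain a derivative.

For a hyperplane $\Pi=\{x\cdot\nu=c\}\subset\R^d$, $|\nu|=1$, with reflection $\sigma_\Pi$, put
\[
T_\Pi\Psi=\frac{\Psi-\Psi\circ\sigma_\Pi}{x\cdot\nu-c}.
\]
By Hardy's inequality, $T_\Pi:H^1\to L^2$ and $T_\Pi^*:L^2\to H^{-1}$ are bounded. A finite measure $\mu$ on a family of hyperplanes defines an operator $\Psi\mapsto(T_\Pi\Psi)_\Pi$ with values in $L^2(\mu;L^2)$. We use two such operators.
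\begin{itemize}
\item $\sB$ acts on $\R^2\times\R^2$. Its hyperplanes are $\{(x-y)\cdot n=0\}$, $n\in\mathbb S^1$, with arc length measure.
\item $\sS$ acts on $\R^2$. Its hyperplanes are $\{x_2=c\}$, with measure $\jp c^{-2}dc$.
\end{itemize}
For any $L^2$ function these are defined almost everywhere, possibly with infinite norm. We also put $\|u\|_*=\|\jp{\partial_2}^{1/2}\jp{x_2}^{-1}u\|_2+\|u\|_2$.

\begin{lem}\label{fact}
We have $\|u\|_*\sim\|\sS u\|_2+\|u\|_2$. If $\Phi$ is a Schwartz function and the integral on the left converges absolutely, then
\begin{equation}\label{Wfact}
|\jp{\WW\Phi,\Phi'}|\lesssim\|\sB\Phi\|_2\|\sB\Phi'\|_2 .
\end{equation}
\end{lem}

\begin{proof}
Suppressing $x_1$, we have
\[
\|\sS u\|_2^2=2\iint\jp{\tfrac{s+s'}2}^{-2}\frac{|u(s)-u(s')|^2}{|s-s'|^2}\,ds\,ds'.
\]
The quantities $\jp{\frac{s+s'}2}^{-1}(u(s)-u(s'))$ and $\jp s^{-1}u(s)-\jp{s'}^{-1}u(s')$ differ by at most $\min(1,|s-s'|)(|u(s)|+|u(s')|)$. The first claim now follows from the difference quotient formula for the $\dot H^{1/2}$-norm.

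Fix $x+y$ and write $x-y=re^{i\theta}$. Then $\WW=\frac i\pi r^{-2}\partial_\theta$. The reflections in $\sB$ are $\theta\mapsto2\omega-\theta$, and the denominators are constant multiples of $r\sin(\theta-\omega)$. If $\Phi=\sum_\ell\Phi_\ell e^{i\ell\theta}$, then
\[
\iint\frac{|\Phi(\theta)-\Phi(\theta-2s)|^2}{\sin^2s}\,d\theta\,ds
=2\pi\sum_\ell|\Phi_\ell|^2\int_0^{2\pi}\frac{4\sin^2\ell s}{\sin^2s}\,ds=16\pi^2\sum_\ell|\ell||\Phi_\ell|^2 .
\]
So $\|\sB\Phi\|_2=c\|r^{-1}|\partial_\theta|^{1/2}\Phi\|_2$, and \eqref{Wfact} follows from Cauchy--Schwarz.
\end{proof}

\subsection{Adapted function spaces}

For functions of $(x^1,\dots,x^n)\in(\R^2)^n$, we write $\sS_i$ and $\sB_{ij}$ for the operators acting on the indicated variables. The next two lemmas are proved in Appendix \ref{sA}.

\begin{lem}[Free evolution]\label{free}
Let $(i\partial_t+\Delta)\Psi=G$ on $I\times(\R^2)^n$ with $\Psi(t_0)\in L^2$. Suppose that one of the following holds:
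\begin{gather}\label{sources}
\begin{gathered}
\|G\|_{L^1L^2}\leq b;\qquad\|G\|_{L^{4/3}_{t,x^i}L^2}\leq b;\\
G=\sS_i^*F\quad\text{or}\quad G=\sB_{ij}^*F,\quad\text{with }\|F\|_{L^2L^2}\leq b .
\end{gathered}
\end{gather}
Then $\Psi\in C(I;L^2)$, and
\[
\|\Psi\|_{L^\infty L^2}+\|\Psi\|_{L^4_{t,x^k}L^2}+\|\sS_k\Psi\|_{L^2L^2}+\|\sB_{kl}\Psi\|_{L^2L^2}\lesssim\|\Psi(t_0)\|_2+b .
\]
The last term is omitted when $G=\sB_{kl}^*F$ for the same pair $\{k,l\}$.
\end{lem}

\begin{lem}[Magnetic evolution]\label{mag}
There is an absolute constant $k_0$ with the following property. Let $a$ be real, with
\begin{equation}\label{abound}
|\partial_2^ka(t,x)|\leq\Lambda\jp{x_2}^{-2}\qquad(k\leq k_0),
\end{equation}
and let $\PP=-2ia\partial_2-i(\partial_2a)$. Then $|\jp{\PP u,u'}|\lesssim_\Lambda\|u\|_*\|u'\|_*$. If $u\in C^1(I;\cS)$ solves $(i\partial_t+\Delta-\PP)u=G+\sS^*F$, then
\[
\|u\|_{L^\infty L^2}+\|\sS u\|_{L^2L^2}\lesssim_\Lambda\|u(t_0)\|_2+\|G\|_{L^1L^2}+\|F\|_{L^2L^2}.
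\]
The same holds when $u$ depends on further spatial variables.
\end{lem}

Let $Z$ be the space of $\Psi$ on $I\times(\R^2)^2$ for which $(i\partial_t+\Delta)\Psi$ is a sum of terms as in \eqref{sources}. Its norm is $\|\Psi(t_0)\|_2$ plus the infimum of the sums of the corresponding $b$'s. It is invariant under exchange of the two variables. For functions on $I\times\R^2$, define
\begin{align*}
\|u\|_Y&=\inf\Big\{\sum_k\|\Psi_k\|_Z\|v_k\|_{L^\infty L^2}:\ u=\sum_k[\Psi_k\,|\,v_k]\ \text{(finite sum)}\Big\},\\
\|G\|_{Y^*}&=\sup\Big\{\int_I|\jp{G(t),u(t)}|\,dt:\ \|u\|_Y\leq1\Big\},\\
\|u\|_X&=\|u\|_Y+\|(i\partial_t+\Delta)u\|_{Y^*}.
\end{align*}
We use $X$ only for a priori estimates on smooth functions.

\begin{lem}\label{XY}
For $u,u'\in Y$,
\begin{gather}
\|u\|_{L^\infty L^2}+\|u\|_{L^4L^4}+\|\sS u\|_{L^2L^2}\lesssim\|u\|_Y,\label{Y1}\\
\|\sB(u\otimes u')\|_{L^2L^2}\lesssim\|u\|_Y\|u'\|_Y.\label{Y2}
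\end{gather}
If $G=G_1+G_2+\sS^*F\in L^1L^2$, then
\begin{equation}\label{Y3}
\|e^{i(t-t_0)\Delta}f+\cD G\|_X\lesssim\|f\|_2+\|G_1\|_{L^1L^2}+\|G_2\|_{L^{4/3}L^{4/3}}+\|F\|_{L^2L^2}.
\end{equation}
For $u_1,u_2,u_3\in C^1(I;\cS)$,
\begin{equation}\label{tri}
\|\cD\cT(u_1,u_2,u_3)\|_X\lesssim\|u_1\|_X\|u_2\|_X\|u_3\|_X .
\end{equation}
\end{lem}

\begin{proof}
The bound \eqref{Y1} follows from Lemma \ref{free} and Cauchy--Schwarz in the contracted variable.

For \eqref{Y2}, let $u=[\Psi\,|\,v]$ and $u'=[\Psi'\,|\,v']$. Then $u\otimes u'$ is the contraction of $\Psi(x^1,x^2)\Psi'(x^3,x^4)$ with $v(x^2)v'(x^4)$, and this contraction commutes with $\sB_{13}$. The function $\Psi\otimes\Psi'$ solves the free equation with source $G\otimes\Psi'+\Psi\otimes G'$, where $G,G'$ are the sources of $\Psi,\Psi'$. Since $\Psi,\Psi'\in L^\infty L^2$, this is a sum of terms as in \eqref{sources}, of size $O(\|\Psi\|_Z\|\Psi'\|_Z)$. The only pairs which occur are $\{1,2\}$ and $\{3,4\}$. So Lemma \ref{free} controls $\sB_{13}(\Psi\otimes\Psi')$, and \eqref{Y2} follows.

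Let $z$ be the function in \eqref{Y3}, and let $z_0$ be a free wave of unit $L^2$-norm. Then $z=[z\otimes z_0\,|\,z_0]$, and $\|z\otimes z_0\|_Z$ is bounded by the right side of \eqref{Y3}. This bounds $\|z\|_Y$. The bound on $\|G\|_{Y^*}$ is dual to \eqref{Y1}. Here we use that smooth functions are dense for the norm $\|\cdot\|_*$.

We turn to \eqref{tri}, and write $\cT=\cT(u_1,u_2,u_3)$. Since
\[
\jp{\cT,u}=\jp{\WW(u_1\otimes u_2),u\otimes u_3},
\]
the bound on $\|\cT\|_{Y^*}$ follows from \eqref{Wfact} and \eqref{Y2}. By the same estimates and the Riesz representation theorem, $\WW(u_1\otimes u_2)=\sB^*F$ with $\|F\|_{L^2L^2}\lesssim\|u_1\|_Y\|u_2\|_Y$. Hence $\Psi=\cD\WW(u_1\otimes u_2)$ satisfies $\|\Psi\|_Z\lesssim\|u_1\|_Y\|u_2\|_Y$.

Put $G_3=(i\partial_t+\Delta)u_3$. Integration by parts in $y$ gives
\[
(i\partial_t+\Delta)[\Psi\,|\,u_3]=\cT-[\Psi\,|\,G_3],\qquad\text{so}\qquad\cD\cT=[\Psi\,|\,u_3]+\cD[\Psi\,|\,G_3].
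\]
The first term has $Y$-norm at most $\|\Psi\|_Z\|u_3\|_{L^\infty L^2}$. For the second, let $\Psi^T(x,y)=\Psi(y,x)$. Then
\[
\|[\Psi\,|\,G_3]\|_{L^1L^2}=\sup_{\|v\|_{L^\infty L^2}\leq1}\int_I|\jp{G_3,[\Psi^T\,|\,v]}|\,dt\leq\|G_3\|_{Y^*}\|\Psi\|_Z,
\]
and \eqref{Y3} applies.
\end{proof}

\begin{lem}\label{magX}
Assume \eqref{abound}. If $w\in C^1(I;\cS)$ and $G\in C(I;\cS)$ satisfy $(i\partial_t+\Delta-\PP)w=G$, then $\|w\|_X\lesssim_\Lambda\|w(t_0)\|_2+\|\cD G\|_X$.
\end{lem}

\begin{proof}
Let $z=e^{i(t-t_0)\Delta}w(t_0)+\cD G$. By the form bound in Lemma \ref{mag}, Lemma \ref{fact}, and the Riesz theorem, $\PP z=G'+\sS^*F$ with
\[
\|G'\|_{L^2L^2}+\|F\|_{L^2L^2}\lesssim_\Lambda\|z\|_{L^\infty L^2}+\|\sS z\|_{L^2L^2}\lesssim\|z\|_Y .
\]
Since $(i\partial_t+\Delta-\PP)(w-z)=\PP z$, Lemma \ref{mag} gives $\|w\|_{L^\infty L^2}+\|\sS w\|_{L^2L^2}\lesssim_\Lambda\|z\|_Y$. So $\PP w$ has a decomposition of the same kind and size. We apply \eqref{Y3} to $w=z+\cD\PP w$.
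\end{proof}

\section{Kicked solutions}\label{s3}

In this section, we state three propositions and deduce the main theorems from them. The first is the stability theory. For $\psi\in\cS$, define the real-linear operator
\[
\cL_\psi w=\cT(\psi,w,\psi)+\cT(\psi,\psi,w).
\]
Since $\operatorname{div}\kk=0$, no derivative need fall on $w$:
\begin{equation}\label{Lker}
\begin{aligned}
\cL_\psi w(x)=-2i\int\kk(x-y)\cdot\Big\{&\big[\nabla\psi(x)\overline\psi(y)+\psi(x)\nabla\overline\psi(y)\big]w(y)\\
&+\big[\nabla\psi(x)\psi(y)-\psi(x)\nabla\psi(y)\big]\overline w(y)\Big\}\,dy .
\end{aligned}
\end{equation}
By \eqref{HLS}, a kernel bounded by $|x-y|^{-1}|g(x)||g'(y)|$ has $L^2$ operator norm $O(\|g\|_4\|g'\|_4)$. So $\cL_\psi$ is bounded on $L^2$.

We call $\psi\in C^1(I;\cS)$ \emph{$\Lambda$-admissible} if $a[\psi]$ satisfies \eqref{abound} and
\begin{equation}\label{adm}
\|\psi\|_{L^\infty L^2}+\|(i\partial_t+\Delta)\psi\|_{L^1L^2}+\|a_0[\psi]\|_{L^\infty L^\infty}+\int_I\|\cL_{\psi(t)}\|_{L^2\to L^2}\,dt\leq\Lambda .
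\end{equation}
Every $\psi\in C^1(I;\cS)$ is admissible for some $\Lambda$.

\begin{prop}[Stability]\label{stab}
For each $\Lambda$ there is $\epsilon_0>0$ with the following property. Let $\psi$ be $\Lambda$-admissible, let $\phi(t_0)\in\cS$, and suppose that
\[
\epsilon:=\|\phi(t_0)-\Gamma^{-1}\psi(t_0)\|_2+\|\cE[\psi]\|_{L^1L^2}\leq\epsilon_0 .
\]
Then the solution $\phi$ exists on $I$, and $\|\phi-\Gamma^{-1}\psi\|_{L^\infty L^2}\lesssim_\Lambda\epsilon$. Two such solutions satisfy $\|\phi-\phi'\|_{L^\infty L^2\cap L^4L^4}\lesssim_\Lambda\|\phi(t_0)-\phi'(t_0)\|_2$.
\end{prop}

\begin{defn}
A \emph{kick} is a function $\vartheta(x)=\int_{-\infty}^{\pm x_2}b(s)^2ds$, with $b\in C_c^\infty(\R;\R)$. Its \emph{cost} is $|\vartheta|=\int b^2$. Let $0<t_1\leq\dots\leq t_n\leq1$. A \emph{kicked solution} with kicks $(t_k,\vartheta_k)_{k=1}^n$ is a Schwartz function on $[0,1]$ which solves \eqref{CSS} on the closed intervals between these times and is multiplied by $e^{i\vartheta_k}$ at time $t_k$.
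\end{defn}

\begin{prop}[Barrier]\label{barrier}
For every $\phi_0\in\cS$ and $\epsilon>0$, there is a kicked solution on $[0,1]$ with datum $\phi_0$ and $\sum_k|\vartheta_k|<\epsilon$.
\end{prop}

\begin{prop}[Realization of a kick]\label{real}
Suppose that the kicked solution with datum $\phi_0\in\cS$ and kicks $(t_k,\vartheta_k)_{k=1}^n$ exists on $[0,1]$, and that $2|\vartheta_1|\leq\delta_0$. Then for every $R$ there is $g\in C_c^\infty(\{|x|>R\})$, with $\|g\|_2^2\leq2|\vartheta_1|$, such that the kicked solution with datum $\phi_0+g$ and kicks $(t_k,\vartheta_k)_{k=2}^n$ exists on $[0,1]$.
\end{prop}

\begin{proof}[Proof of Theorems \ref{main} and \ref{far}, assuming Propositions \ref{stab}, \ref{barrier}, and \ref{real}]
Let $\mathcal O$ be the set of points of $L^2$ having a neighborhood with two properties: all Schwartz data in it give solutions on $[0,1]$, and the map from these data to $C([0,1];L^2)\cap L^4L^4$ is Lipschitz. The set $\mathcal O$ is open, and the solution map extends to it by density. If $v$ is a Schwartz solution on $[0,1]$, then Proposition \ref{stab} with $\psi=\Gamma v$ shows that $v(0)\in\mathcal O$.

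Let $v_0\in\cS$ and $\epsilon,R>0$. Proposition \ref{barrier} gives a kicked solution with datum $v_0$ and $2\sum|\vartheta_k|<\min(\epsilon^2,\delta_0)$. We apply Proposition \ref{real} $n$ times, each time with a larger radius, so that the added functions have disjoint supports. Their sum $g$ is supported in $\{|x|>R\}$ and has $\|g\|_2<\epsilon$. The solution with datum $v_0+g$ exists on $[0,1]$, so $v_0+g\in\mathcal O$.

Put $\cG_+=e^{i|x|^2/4}\mathcal O$. Let $\cG_-$ be its image under time reversal, and let $\cG=\cG_+\cap\cG_-$. These sets are open. By the previous paragraph, Theorem \ref{far} holds with $\cG_+$ or $\cG_-$ in place of $\cG$. We first move $\phi_0$ into $\cG_+$, and then into $\cG_-$ by a perturbation so small that it stays in $\cG_+$. This proves Theorem \ref{far}, and hence the density of $\cG$.

Let $\phi_0\in\cG_+$, and let $v\in C([0,1];L^2)$ be the solution with datum $e^{-i|x|^2/4}\phi_0$. Put $\phi=\mathcal Cv$ on $[0,\infty)$. The transform $\mathcal C$ preserves Schwartz solutions, free waves, and the $L^\infty L^2$ and $L^4L^4$ norms. This gives the first assertion of Theorem \ref{main} for $t\geq0$. With $\tau=t/(1+t)$ and $\phi_+=e^{i|x|^2/4}e^{-i\Delta}v(1)$,
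\[
\|\phi(t)-e^{it\Delta}\phi_+\|_2=\|v(\tau)-e^{i(\tau-1)\Delta}v(1)\|_2\to0\quad\text{as }t\to\infty .
\]

Finally, let $\phi_0\in\cG_+\cap H^1$. We approximate it in $H^1$ by Schwartz data. By continuous dependence, the $H^1$-solution agrees with $\phi$ on its forward lifespan. The set $v([0,1])$ is compact in $L^2$, so there is $\lambda$ with $\|(|v(\tau)|-\lambda)_+\|_2^2\leq\delta_0$ for all $\tau$. By \eqref{pc}, the same bound holds for $\phi(t)$, $t\geq0$. Lemma \ref{energy} now bounds the $H^1$-solution uniformly, so it is forward global. Negative times follow by time reversal.
\end{proof}

\section{Main bootstrap}\label{s4}

In this section, we prove Proposition \ref{stab}. Implicit constants may depend on $\Lambda$.

\subsection{Equation of the remainder}

The functions $\chi,a,a_0,\cE$ and the operator $\PP$ are those of $\psi$. On the lifespan of $\phi$, write
\[
\widetilde\phi=e^{i\chi}\phi=\psi+w,\qquad\rho=|\widetilde\phi|^2-|\psi|^2,\qquad\alpha=\kk*\rho,\qquad\beta=-2\gamma*\Im(\overline\psi\cE).
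\]
Note that $|w|=|\phi-\Gamma^{-1}\psi|$. By \eqref{dchi}, the potentials of $\widetilde\phi$ are
\begin{align*}
A-\nabla\chi&=a\ee_2+\alpha,\\
A_0-\partial_t\chi&=a_0+\beta-2\kk*\Big(\Im(\overline{\widetilde\phi}\nabla\widetilde\phi-\overline\psi\nabla\psi)+a\rho\,\ee_2+\alpha|\widetilde\phi|^2\Big).
\end{align*}
We insert these into the covariant equation for $\widetilde\phi$ and subtract \eqref{err}. By \eqref{Tuvv}, the derivative terms other than $\PP\widetilde\phi$ add up to $\cT(\widetilde\phi,\widetilde\phi,\widetilde\phi)-\cT(\widetilde\phi,\psi,\psi)$. Hence
\begin{equation}\label{weq}
(i\partial_t+\Delta-\PP)w=G(w):=-\cE+\beta\widetilde\phi+(a^2+a_0)w+\cL_\psi w+R_{\rm der}+R_{\rm pot},
\end{equation}
where
\begin{align*}
R_{\rm der}&=\cT(w,w,\psi)+\cT(w,\psi,w)+\cT(\widetilde\phi,w,w),\\
R_{\rm pot}&=\Big[2a\alpha_2+|\alpha|^2-2\kk*\big(a\rho\,\ee_2+\alpha|\widetilde\phi|^2\big)\Big]\widetilde\phi-|\widetilde\phi|^2\widetilde\phi+|\psi|^2\psi .
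\end{align*}

\subsection{Estimates of the remainders}

By \eqref{adm} and \eqref{Y3}, $\|\psi\|_X\lesssim1$ on every subinterval. Given $\eta>0$, we split $I$ into $O_\eta(1)$ intervals $I'$ such that
\[
|I'|+\|\psi\|_{L^4(I'\times\R^2)}+\int_{I'}\|\cL_\psi\|_{L^2\to L^2}\,dt\leq\eta .
\]

\begin{lem}
On each $I'$, we have $\|\cD G(0)\|_X\lesssim\|\cE\|_{L^1L^2}$. If $\|w\|_X,\|w'\|_X\leq1$, then
\begin{equation}\label{Glip}
\|\cD(G(w)-G(w'))\|_X\lesssim\big(\eta+\|\cE\|_{L^1L^2}+\|w\|_X+\|w'\|_X\big)\|w-w'\|_X .
\end{equation}
\end{lem}

\begin{proof}
Since $\|\beta\|_{L^1L^\infty}\lesssim\|\cE\|_{L^1L^2}$, the first four terms of $G$ are estimated in $L^1L^2$. Each term of $R_{\rm der}$ is at least quadratic in $w$, and we apply \eqref{tri}.

For $R_{\rm pot}$, \eqref{HLS} gives
\[
\|\alpha\|_{L^4L^4}+\|\kk*(a\rho\,\ee_2)\|_{L^4L^4}\lesssim\|\rho\|_{L^4L^{4/3}}\lesssim\|w\|_{L^\infty L^2}\big(\|\psi\|_{L^4L^4}+\|w\|_{L^4L^4}\big).
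\]
We estimate $\widetilde\phi$ in $L^4L^4$. The terms containing $a$ are then in $L^2L^2\subset L^1L^2$. The term $|\alpha|^2\widetilde\phi$ and the local cubic terms are in $L^{4/3}L^{4/3}$. Finally, $\kk*(\alpha|\widetilde\phi|^2)\in L^{4/3}L^4$, so its product with $\widetilde\phi$ is in $L^1L^2$. Every monomial of $R_{\rm pot}$ contains $w$, and those which are linear in $w$ carry a factor $\|\psi\|_{L^4L^4}\leq\eta$. Now \eqref{Glip} follows from multilinearity, \eqref{Y1}, and \eqref{Y3}.
\end{proof}

\subsection{Closing the bootstrap}

\begin{proof}[Proof of Proposition \ref{stab}]
We fix $\eta$ small in terms of $\Lambda$. It suffices to argue on one interval $I'$, whose left endpoint we still call $t_0$, and then to iterate.

For $t\in I'$ in the lifespan of $\phi$, let $N(t)=\|w\|_{X([t_0,t])}$. By Lemma \ref{magX} and \eqref{Glip}, there are $c_1,C_1>0$, depending only on $\Lambda$, such that
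\begin{equation}\label{boot}
N(t)\leq c_1\quad\Longrightarrow\quad N(t)\leq C_1\epsilon .
\end{equation}
To propagate this, we write on $[t_0,t+h]$
\[
w=\mathbf 1_{[t_0,t]}w+\mathbf 1_{(t,t+h]}e^{i(\cdot-t)\Delta}w(t)+\cD\big(\mathbf 1_{(t,t+h]}(i\partial_t+\Delta)w\big).
\]
The $Y$-norm does not increase under multiplication by a characteristic function of time. Nor does it increase under extension by zero to later times: extend each $\Psi_k$ by the free flow and each $v_k$ by zero. So \eqref{Y1} and \eqref{Y3} give
\[
N(t+h)\leq C_0N(t)+O_w(h),\qquad N(t_0+h)\leq C_0\epsilon+O_w(h).
\]
Here $C_0$ is absolute, and $O_w(h)$ is uniform on compact parts of the lifespan. If $\epsilon_0$ is small, these bounds and \eqref{boot} give $N(t)\leq C_1\epsilon$ for all such $t$.

Let $\lambda=\|\psi\|_{L^\infty L^\infty}$. Then $(|\phi|-\lambda)_+\leq|w|$, and $\|w\|_{L^\infty L^2}^2\leq\delta_0$ if $\epsilon_0$ is small. By Lemma \ref{energy}, $\phi$ stays bounded in $H^1$. Hence it exists on all of $I'$.

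For two solutions, $|\phi-\phi'|=|w-w'|$. Lemma \ref{magX} and \eqref{Glip} give $\|w-w'\|_X\lesssim\|w(t_0)-w'(t_0)\|_2$, and we conclude by \eqref{Y1}.
\end{proof}

\section{The logarithmic barrier}\label{s5}

In this section, we prove Proposition \ref{barrier}. All states have the charge $M=M[\phi_0]$, since kicks do not change $|\phi|$. For a state $\phi$, we write
\[
\varrho(x_2)=\int|\phi|^2dx_1,\qquad j(x_2)=\int J_2\,dx_1,\qquad d=\|\D\phi\|_2 .
\]
Along \eqref{CSS} we have $\partial_t\varrho=-2j'$. For real $\vartheta=\vartheta(x_2)$,
\begin{equation}\label{Ekick}
E[e^{i\vartheta}\phi]=E[\phi]+\int\vartheta'j\,dx_2+\frac12\int(\vartheta')^2\varrho\,dx_2 .
\end{equation}

\subsection{Concentration of the marginal}

\begin{lem}
We have
\begin{equation}\label{marg}
\|\varrho'\|_1\leq2M^{1/2}d,\qquad\|\varrho'\|_2\leq2M^{1/4}d^{3/2},\qquad d\leq2E^{1/2}+M^{1/2}\|\varrho\|_2^2 .
\end{equation}
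\end{lem}

\begin{proof}
We have $|\varrho'|\leq2\varrho^{1/2}\|\partial_2|\phi|\|_{L^2_{x_1}}$ and $|\nabla|\phi||\leq|\D\phi|$. This gives the first bound, hence $\|\varrho\|_\infty\leq M^{1/2}d$, and then the second bound. By the one-dimensional inequality $\|f\|_4^4\leq\|f\|_2^3\|f'\|_2$,
\[
\|\phi\|_4^4\leq\int\varrho^{3/2}\|\partial_1|\phi|\|_{L^2_{x_1}}dx_2\leq\|\varrho\|_\infty^{1/2}\|\varrho\|_2\,d\leq M^{1/4}\|\varrho\|_2\,d^{3/2}.
\]
Recall that $d^2=2E+\frac12\|\phi\|_4^4$. If $d^2>4E$, then $d^2\leq\|\phi\|_4^4$, and so $d\leq M^{1/2}\|\varrho\|_2^2$.
\end{proof}

\subsection{Construction of the kicks}

\begin{proof}[Proof of Proposition \ref{barrier}]
\textbf{Step 1.} Choice of the parameters.

Put $E_1=E[\phi_0]+2$, and let $\varrho_0$ be the marginal of $\phi_0$. Fix $\kappa>0$ so small that
\[
\kappa\log(1+\|\varrho_0\|_2^2)\leq1,\qquad16\kappa\big((ME_1)^{1/2}+M\big)<\epsilon/2 .
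\]
Set $R=2E_1^{1/2}+2M^{1/2}e^{E_1/\kappa}$. By Proposition \ref{lwp} and Lemma \ref{energy}, there are $h_0,R_1$ such that a solution starting with $d\leq R$ exists for time $h_0$ and keeps $d\leq R_1$.

Let $\zeta\geq0$ be an even mollifier on $\R$, supported in $[-\delta,\delta]$, where $2\delta M^{1/4}(R_1+1)^{3/2}\leq1$. Define
\[
\cV=1+\|\zeta*\varrho\|_2^2,\qquad\mathcal F=E+\kappa\log\cV,\qquad U=4\kappa\,\frac{\zeta*\zeta*\varrho}{\cV}.
\]
If $d\leq R_1+1$, then $\|\varrho-\zeta*\varrho\|_2\leq\delta\|\varrho'\|_2\leq1$. So \eqref{marg} gives
\begin{equation}\label{dV}
d\leq2E^{1/2}+2M^{1/2}\cV .
\end{equation}
Since $E\geq0$ by \eqref{sd}, and $\cV\geq1$, we obtain
\begin{equation}\label{trap}
d\leq R_1+1\ \text{ and }\ \mathcal F\leq E_1\quad\Longrightarrow\quad E\leq E_1\ \text{ and }\ d\leq R .
\end{equation}
Moreover, if $d\leq R_1$ and $E\leq E_1$, then \eqref{marg} and \eqref{dV} give
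\begin{equation}\label{cost}
\|U'\|_1\leq8\kappa M^{1/2}d/\cV\leq16\kappa\big((ME_1)^{1/2}+M\big)<\epsilon/2 .
\end{equation}
From now on, implicit constants may depend on all the parameters chosen so far.

\textbf{Step 2.} One time step.

Start from a state with $d\leq R$ and $E\leq E_1$, and solve \eqref{CSS} for a time $h\leq h_0$. The energy is constant, and
\[
\frac d{dt}\,\kappa\log\cV=q:=\int U'j\,dx_2=\int U'\Im(\overline\phi\,\partial_2\phi)\,dx+\int U'A_2|\phi|^2dx .
\]
On bounded subsets of $H^1$, the functional $q$ is Lipschitz for the $L^2$-distance. Indeed, $U'$ and $U''$ are bounded in $L^\infty$ and depend in a Lipschitz way on $\varrho\in L^1$. In the first integral we integrate by parts when $\partial_2$ falls on the difference of two states. In the second we use \eqref{HLS}.

Also $\partial_t\phi$ is bounded in $H^{-1}$, so $\|\phi(t)-\phi(t')\|_2\lesssim|t-t'|^{1/2}$. Hence $\mathcal F$ changes by $hq+O(h^{3/2})$ during the step, where $q$ is evaluated at the end of the step.

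At that time, we approximate the square roots of the positive and negative parts of $-hU'$ by $C_c^\infty$ functions, in $L^2\cap L^\infty$. This gives two kicks $\vartheta^+,\vartheta^-$ whose sum $\vartheta$ satisfies
\[
\|\vartheta'+hU'\|_\infty\leq h^2,\qquad|\vartheta^+|+|\vartheta^-|\leq h\|U'\|_1+h^2 .
\]
We apply both kicks. They leave $\cV$ unchanged, and by \eqref{Ekick} they change $E$ by $-hq+O(h^2)$. Altogether, $\mathcal F$ changes by $O(h^{3/2})$, and the new state has $d\leq R_1+O(h)$.

\textbf{Step 3.} Iteration.

Initially $\mathcal F\leq E_1-1$, and $d\leq R$ by \eqref{marg}. Take $h=1/n$ with $n$ large. After $k\leq n$ steps we have $\mathcal F\leq E_1-1+O(kh^{3/2})\leq E_1$ and $d\leq R_1+1$. By \eqref{trap}, the next step can be performed. We thus reach time $1$. By \eqref{cost}, the total cost is at most $\epsilon/2+h<\epsilon$.
\end{proof}

\section{Realization of kicks by fast wave packets}\label{s6}

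In this section, we prove Proposition \ref{real}. After the rotation $x\mapsto-x$ if necessary, we may assume that $\vartheta_1=\int_{-\infty}^{x_2}b^2$. We work in the axial gauge. Let $u$ be the image under $\Gamma$ of the given kicked solution. It satisfies $\cE[u]=0$ between the kicks, and it receives the same kicks.

\subsection{The approximate solution}

For $f\in\cS$, put
\[
\Theta[f](x_2)=\frac12\int_{\{y_2<x_2\}}|f(y)|^2dy .
\]
If $\cE[f]=0$, the continuity equation shows that
\begin{equation}\label{string}
(a_0[f],a[f])\to-(\partial_t\Theta[f],\partial_2\Theta[f])\quad\text{as }x_1\to+\infty .
\end{equation}
Both potentials tend to zero as $x_1\to-\infty$. So a lump has no field on its left, and a pure gauge field on its right.

Choose $b_0\in C_c^\infty(\R)$ with $\|b_0\|_2=1$, and let $f_*=\sqrt2\,b_0(x_1)b(x_2)$. Then $\Theta[f_*]=\vartheta_1$ and $M[f_*]=2|\vartheta_1|\leq\delta_0$. We define $f$ on $[0,1]$ as follows. Before the first kick, it is the solution of $\cE[f]=0$ with value $f_*$ at time $t_1$. At that time it is multiplied by $e^{-i\Theta[u(t_1)]}$. Afterwards it solves $\cE[f]=0$ and receives the kicks $(t_k,\vartheta_k)_{k=2}^n$. By Lemma \ref{energy}, $f$ exists on $[0,1]$.

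Consider the boost
\[
[\mathsf G_Kf](t,x)=e^{i(Kx_1-K^2t)}f\big(t,x-2K(t-t_1)\ee_1\big).
\]
It commutes with $i\partial_t+\Delta$, with the nonlinear terms of \eqref{err}, and with multiplication by functions of $(t,x_2)$. Set
\begin{equation}\label{app}
\psi_K=\widetilde u+\mathsf G_K\widetilde f,\qquad
(\widetilde u,\widetilde f)=\begin{cases}(e^{i\Theta[f]}u,\ f)&\text{before the first kick},\\(u,\ e^{i\Theta[u]}f)&\text{after the first kick}.\end{cases}
\end{equation}
Neither $\widetilde u$ nor $\widetilde f$ jumps at the first kick, because $\Theta[f_*]=\vartheta_1$. At the $k$-th kick, $k\geq2$, the function $\psi_K$ is multiplied by $e^{i\vartheta_k}$. On each closed interval between these times, $\widetilde u$ and $\widetilde f$ belong to $C^1_t\cS$. They do not depend on $K$.

\begin{lem}\label{approx}
On each of these intervals, $\psi_K$ is $\Lambda$-admissible with $\Lambda$ independent of $K\geq1$. Moreover, $\|\cE[\psi_K]\|_{L^1L^2}\to0$ as $K\to\infty$.
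\end{lem}

\begin{proof}
\textbf{Step 1.} The error.

The potentials $a[\psi_K]$ and $a_0[\psi_K]$ involve no $x_1$-derivative. Hence \eqref{abound} and the first three bounds in \eqref{adm} hold uniformly in $K$, and $\cE[\psi_K]$ is bounded in $L^\infty L^2$. By dominated convergence, it suffices to show that $\|\cE[\psi_K](t)\|_2\to0$ for each fixed $t\neq t_1$.

Let $t<t_1$. The packet then moves off to the left as $K\to\infty$. All products of $x_2$-derivatives of $\widetilde u$ with those of $\mathsf G_K\widetilde f$ tend to zero in $L^\infty$ and in $L^\infty_{x_2}L^1_{x_1}$. In the frame of the packet, $a[\psi_K]$, $\partial_2a[\psi_K]$, and $a_0[\psi_K]$ converge locally uniformly to the corresponding quantities for $f$. In the rest frame, \eqref{string} gives, locally uniformly and together with the $x_2$-derivative of the first limit,
\[
a[\psi_K]\to a[u]-\partial_2\Theta[f],\qquad a_0[\psi_K]\to a_0[u]-\partial_t\Theta[f].
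\]
For the second limit we used
\[
\Im(\overline{\widetilde u}\,\partial_2\widetilde u)+(a[u]-\partial_2\Theta[f])|\widetilde u|^2=J_2^u .
\]
These limits are the potentials of $u$ after the gauge transformation by $\Theta[f]$. So each lump solves the equation exactly with its limiting potentials. The potentials are uniformly bounded and the lumps are Schwartz, so $\|\cE[\psi_K](t)\|_2\to0$. For $t>t_1$, the roles of $u$ and $f$ are exchanged.

\textbf{Step 2.} The operator $\cL_{\psi_K}$.

Write $F=\mathsf G_K\widetilde f$. Then $\nabla\psi_K=iK\ee_1F+O_{L^4}(1)$ and $\psi_K=O_{L^4}(1)$. So the terms of \eqref{Lker} without a factor $K$ are uniformly bounded on $L^2$. In the terms with a factor $K$, the products of $F$ with itself cancel. The kernels which remain are bounded by
\[
K\,\frac{|x_2-y_2|}{|x-y|^2}\big(|F(x)||\widetilde u(y)|+|\widetilde u(x)||F(y)|\big).
\]
Let $\ell=2K(t-t_1)$ and $y'=y-\ell\ee_1$. We have $\jp\ell\lesssim\jp x\jp{x-y}\jp{y'}$ and $|x_2-y_2|\lesssim\jp x\jp{y'}$. Therefore
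\[
\frac{|x_2-y_2|}{|x-y|^2}\lesssim\jp\ell^{-2}\jp x^3\jp{y'}^3\big(1+|x-y|^{-1}\big).
\]
The weights are absorbed by the Schwartz functions $\widetilde u(x)$ and $\widetilde f(y')$. The other term is symmetric. We obtain
\[
\|\cL_{\psi_K(t)}\|_{L^2\to L^2}\lesssim1+K\jp{K(t-t_1)}^{-2},
\]
whose integral in time is bounded uniformly in $K$.
\end{proof}

\subsection{The exact solution}

\begin{proof}[Proof of Proposition \ref{real}]
We first compute the datum in the Coulomb gauge. All functions in this paragraph are taken at $t=0$. Since $t_1>0$, the packet moves off to the left as $K\to\infty$, and
\[
\|\chi[\psi_K]-\chi[u]-\chi[\mathsf G_Kf]\|_\infty\to0 .
\]
As $y_1\to-\infty$, $\gamma(x-y)$ tends to $0$ if $y_2<x_2$, and to $-\frac12$ if $y_2>x_2$. Hence
\[
\chi[\mathsf G_Kf]\to\Theta[f]-\tfrac12M[f]=\Theta[f]-|\vartheta_1|\quad\text{pointwise}.
\]
By \eqref{app} and dominated convergence, $e^{-i\chi[\psi_K]}\widetilde u\to e^{i|\vartheta_1|}\phi_0$ in $L^2$.

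Let $g_K$ be the product of $e^{-i|\vartheta_1|}e^{-i\chi[\psi_K]}\mathsf G_Kf$ with a smooth cutoff, valued in $[0,1]$, to a disc of radius comparable to $K^{1/2}$ centered at $-2Kt_1\ee_1$. Then $g_K\in C_c^\infty(\{|x|>R\})$ for large $K$, $\|g_K\|_2^2\leq2|\vartheta_1|$, and
\[
\|e^{i|\vartheta_1|}(\phi_0+g_K)-\Gamma^{-1}\psi_K(0)\|_2\to0 .
\]

Let $\phi_K$ start from $e^{i|\vartheta_1|}(\phi_0+g_K)$ and receive the kicks $(t_k,\vartheta_k)_{k=2}^n$. At each of these kicks, $\phi_K$ and $\Gamma^{-1}\psi_K$ are multiplied by the same phase, so their $L^2$-distance does not change. Neither of them jumps at the first kick. By Lemma \ref{approx}, we can apply Proposition \ref{stab} successively on the finitely many intervals between $0,t_1,\dots,t_n,1$. For large $K$, it follows that $\phi_K$ exists on $[0,1]$. We remove the constant phase and take $g=g_K$.
\end{proof}

\appendix

\section{Smoothing estimates}\label{sA}

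\subsection{Magnetic local smoothing}

\begin{proof}[Proof of Lemma \ref{mag}]
The operator $\jp{x_2}\PP\jp{x_2}$ is of first order in $x_2$, with bounded Lipschitz coefficients. It maps $H^{1/2}_{x_2}$ to $H^{-1/2}_{x_2}$, which is the form bound.

For the evolution we use a positive commutator, as in \cite{Doi}. Let $Q$ be the Weyl quantization, in the variable $x_2$ only, of $\arctan(x_2)\,\xi_2/\jp{\xi_2}$. It is self-adjoint, bounded for $\|\cdot\|_2$ and for $\|\cdot\|_*$, and it commutes with the derivatives in the other variables. The commutator $i[-\partial_2^2,Q]$ has symbol $2\jp{x_2}^{-2}\jp{\xi_2}$, up to order zero. The commutator $[\PP,Q]$ has order zero, uniformly in the other variables. Hence
\[
\jp{i[-\Delta+\PP,Q]u,u}\geq\|u\|_*^2-C_\Lambda\|u\|_2^2 .
\]
Let $X_1=\|u\|_{L^\infty L^2}$ and $X_2=\|\sS u\|_{L^2L^2}$, and let $b$ be the right side of the desired estimate. The operator $\PP$ is symmetric. Differentiating $\|u\|_2^2$ and $\jp{Qu,u}$ in time, and using Lemma \ref{fact}, we get
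\[
X_1^2\lesssim b^2+b(X_1+X_2),\qquad X_2^2\lesssim_\Lambda X_1^2+b(X_1+X_2).
\]
Therefore $X_1+X_2\lesssim_\Lambda b$.
\end{proof}

\subsection{A resolvent estimate}

\begin{lem}\label{res}
Let $\nu,\nu'\in\R^2$ be unit vectors with $|\nu\cdot\nu'|\leq\frac34$. Let $f,g\in\cS(\R^2)$, with $f=0$ on $\{p\cdot\nu'=0\}$ and $g=0$ on $\{p\cdot\nu=0\}$. Then, uniformly in $\mu\in\R\setminus\{0\}$,
\[
\Big|\int\frac{f(p)\overline{g(p)}}{|p|^2-\mu\pm i0}\,dp\Big|\lesssim\|\partial_{\nu'}f\|_2\|\partial_\nu g\|_2 .
\]
\end{lem}

\begin{proof}
By scaling, we may take $\mu=\pm1$. We use the orthonormal coordinates $(\sigma,\zeta)=(p\cdot\nu,p\cdot\nu^\perp)$ and $(\sigma',\zeta')=(p\cdot\nu',p\cdot\nu'^\perp)$. By Hardy's inequality,
\[
\int\frac{|fg|}{|p|^2}\leq\|f/\sigma'\|_2\|g/\sigma\|_2\lesssim\|\partial_{\nu'}f\|_2\|\partial_\nu g\|_2 .
\]
This treats $\mu=-1$, and also the region away from the unit circle when $\mu=1$.

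By transversality, $|\sigma|+|\sigma'|\gtrsim1$ near the circle. After a finite partition of unity, and by symmetry, we may insert a smooth cutoff $\eta$ to a small disc centered on the circle on which $|\sigma'|\gtrsim1$. We use $(\zeta,\zeta')$ as coordinates; the Jacobian is comparable to $1$. The disc lies in $\{|\zeta|\leq2,\ \zeta'\in I'\}$ for a compact interval $I'\subset(-1,1)$.

For $\zeta'\in I'$, let $p^*$ be the point of the circle which has this $\zeta'$ and whose $\sigma'$ has the same sign as on the disc. Denote its $(\sigma,\zeta)$-coordinates by $(\sigma^*,h(\zeta'))$. Then $|p-p^*|\sim|\zeta-h(\zeta')|$, and on the disc
\[
|p|^2-1=q(p)\,(\zeta-h(\zeta')),\qquad q\text{ smooth},\quad|q|\sim1 .
\]
On the circle, $|d\zeta'|$ is at most the arc length. So for $H\geq0$,
\begin{equation}\label{push}
\int_{I'}H(h(\zeta'))\,d\zeta'\leq2\int_{-1}^1\frac{H(y)}{\sqrt{1-y^2}}\,dy,\qquad\text{and}\qquad|\sigma^*|=\sqrt{1-h(\zeta')^2}.
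\end{equation}

Put $g^\sharp(\zeta)=\|\partial_\sigma g(\cdot,\zeta)\|_{L^2_\sigma}$ and $f^\sharp(\zeta')=\|\partial_{\sigma'}f(\cdot,\zeta')\|_{L^2_{\sigma'}}$. Then
\[
|g(\sigma_1,\zeta)-g(\sigma_2,\zeta)|\leq|\sigma_1-\sigma_2|^{1/2}g^\sharp(\zeta),\qquad g(0,\zeta)=0,
\]
and similarly for $f$. Hence, for $|\zeta|\leq2$ and $\zeta'\in I'$,
\[
\frac{\eta f}q(p)\,\overline{g(p)}=\frac{\eta f}q(p^*)\,\overline{g(\sigma^*,\zeta)}+O\big(|\zeta-h(\zeta')|^{1/2}f^\sharp(\zeta')g^\sharp(\zeta)\big).
\]
We divide by $\zeta-h(\zeta')\pm i0$ and integrate.

For the main term, let
\[
\mathcal Hg(\sigma,y)=\int_{-2}^2\frac{\overline{g(\sigma,\zeta)}}{\zeta-y\pm i0}\,d\zeta .
\]
It vanishes at $\sigma=0$, and $\|(\mathcal Hg)^\sharp\|_2\lesssim\|g^\sharp\|_2$ by the boundedness of the Hilbert transform. So the main term is at most
\[
C\int_{I'}f^\sharp(\zeta')\,|\sigma^*|^{1/2}(\mathcal Hg)^\sharp(h(\zeta'))\,d\zeta'\lesssim\|f^\sharp\|_2\|g^\sharp\|_2,
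\]
by Cauchy--Schwarz and \eqref{push}.

The error term is at most $C\int_{I'}f^\sharp(\zeta')H_0(h(\zeta'))\,d\zeta'$, where $H_0=(\mathbf 1_{|y|\leq3}|y|^{-1/2})*g^\sharp$. By Young's inequality, $\|H_0\|_6\lesssim\|g^\sharp\|_2$. Since $(1-y^2)^{-1/2}\in L^{3/2}(-1,1)$, \eqref{push} gives $\|H_0\circ h\|_{L^2(I')}\lesssim\|g^\sharp\|_2$. This completes the proof.
\end{proof}

\subsection{Reflections across transversal hyperplanes}

\begin{lem}\label{refl}
Let $\Pi,\Pi'\subset\R^d$ be hyperplanes with unit normals $\nu,\nu'$. Then $\|T_\Pi e^{it\Delta}f\|_{L^2_{t,x}}\lesssim\|f\|_2$. If $|\nu\cdot\nu'|\leq\frac34$, then
\[
\|T_\Pi\cD T_{\Pi'}^*F\|_{L^2L^2}\lesssim\|F\|_{L^2L^2}.
\]
\end{lem}

\begin{proof}
The operator $T_\Pi$ commutes with the tangential part of the flow. So for the first bound we may assume that $d=1$, $\Pi=\{0\}$, and $f$ is odd. Then $e^{it\Delta}f=c\int_0^\infty e^{-it\sigma^2}\sin(\sigma x)\widehat f(\sigma)d\sigma$. By Plancherel's theorem in $t$,
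\[
\iint\frac{|e^{it\Delta}f|^2}{x^2}\,dt\,dx=c'\int_0^\infty\frac{|\widehat f(\sigma)|^2}\sigma\int\frac{\sin^2\sigma x}{x^2}\,dx\,d\sigma=c''\|f\|_2^2 .
\]
By duality, $\cD T_{\Pi'}^*$ is bounded from $L^2L^2$ to $C(I;L^2)$.

For the second bound, we translate so that both hyperplanes contain the origin. By density, Fatou's lemma, and duality, it suffices to estimate $\int\jp{\cD f,g}dt$ for $f=T_{\Pi'}^*F$ and $g=T_\Pi^*G$, where $F$ and $G$ are test functions on $I\times\R^d$ vanishing near $\Pi'$ and $\Pi$, respectively. Then
\[
g=\frac{G+G\circ\sigma_\Pi}{x\cdot\nu}
\]
is a test function which is odd across $\Pi$. Its space-time Fourier transform therefore vanishes on $\{p\cdot\nu=0\}$, and $\|\partial_\nu\widehat g\|_2\lesssim\|G\|_2$. The same holds for $f$ with $\nu'$. Up to a constant, the pairing equals
\[
\int\frac{\widehat f\,\overline{\widehat g}}{\tau+|p|^2-i0}\,dp\,d\tau .
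\]
We apply Lemma \ref{res} in the plane spanned by $\nu$ and $\nu'$, and Cauchy--Schwarz in $\tau$ and in the remaining frequencies.
\end{proof}

\begin{proof}[Proof of Lemma \ref{free}]
For free waves, the $L^4_{t,x^k}L^2$ bound is the Strichartz estimate on $\R^2$ combined with Minkowski's inequality. The bounds for $\sS_k$ and $\sB_{kl}$ follow by integrating Lemma \ref{refl} against the finite measures which define them. By duality, each source in \eqref{sources} gives a solution in $C(I;L^2)$ with the stated $L^\infty L^2$ bound.

Composing these bounds, we control the Duhamel integral without the restriction $s<t$. The Christ--Kiselev lemma \cite{CK} restores this restriction whenever the time exponent of the source is smaller than that of the norm. This leaves only the sources $\sS_i^*F$ and $\sB_{ij}^*F$, measured by $\sS_k$ or $\sB_{kl}$.

The case of $\sS_i^*F$ measured by $\sS_i$ is Lemma \ref{mag} with $a=0$, extended by density. The case of $\sB_{ij}^*F$ measured by $\sB_{ij}$ is excluded. In all other cases the normals satisfy $|\nu\cdot\nu'|\leq2^{-1/2}<\frac34$. Indeed, the normals of $\sS_i$ have the single nonzero component $\ee_2$, and those of $\sB_{ij}$ have the two nonzero components $\pm n/\sqrt2$. We apply Lemma \ref{refl} to each pair of hyperplanes and integrate against the two finite measures.
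\end{proof}

\end{document}
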